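\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\ind}{ind}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
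\newcommand{\spinc}{spin\textsuperscript{c}}

\begin{document}
\setcounter{tocdepth}{1}
\title{Real Seiberg--Witten theory and the Arf invariant of a companion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that no cable or iterated cable of a knot with Arf invariant one is smoothly slice, and that those with even winding number have infinite order in the smooth concordance group. No other condition is placed on the knot. The obstruction persists under connected sums of $(2n,1)$-cables with different companions, and under any further satellite operation with nonzero winding number. The proof applies real Seiberg--Witten theory to a cyclic cover that is trivial over the companion, and recovers the Rokhlin invariant of a surgery on the companion.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Real Seiberg--Witten theory studies the solutions that are preserved by an involution of the manifold combined with charge conjugation \cite{Nak13,KMT24,KMT25,Li22}. Its framed form, in which one does not divide by the constant gauge transformations, underlies Miyazawa's exotic projective planes \cite{Miy23} and Li's framed Floer homology \cite{Li26}. One of the main applications of the theory is the theorem of Kang, Park and Taniguchi that every nontrivial cable of the figure-eight knot has infinite concordance order \cite{KPT26,KPT25}.

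That theorem addresses a question of Miyazaki \cite[Question~3]{Miy94}: can a nontrivial cable of a non-slice knot be slice? Write $K_{p,q}$ for the cable of $K$ with winding number $p\ge 2$. The critical case is $q=\pm1$. For $p$ odd, $K_{p,1}$ has the same Arf invariant as $K$. For $p$ even, its Arf invariant is always zero. If moreover $K$ is strongly negative amphichiral, then $K_{p,1}$ is algebraically slice and is slice in a rational homology ball \cite{Kaw09,KW18}. The published obstructions in this situation all rest on a computation or construction for special companions.

This paper shows that the Arf invariant of the companion remains an obstruction for every companion. All manifolds and discs are smooth, $O$ denotes the unknot, and $-K$ denotes the reversed mirror image of $K$.

\begin{theorem}\label{thm:main}
Let $K\subset S^3$ be a knot with $\Arf(K)=1$. Then no cable or iterated cable of $K$ is slice. If at least one of the cabling operations has even winding number, then the resulting knot has infinite order in the concordance group.
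\end{theorem}

This is a consequence of the following statement, in which the companions may differ.

\begin{theorem}\label{thm:sum}
Let $P$ be a pattern with nonzero winding number such that $P(O)$ is slice. Let $K_1,\dots,K_k$ be knots and $p_1,\dots,p_k$ positive even integers. Suppose that
\[
J=P\big((K_1)_{p_1,1}\big)\#\cdots\#P\big((K_k)_{p_k,1}\big)
\]
bounds a disc in a $\bZ/2$-homology ball. Then $\Arf(K_i)=0$ for every $i$ such that the exponent of $2$ in $p_i$ is smallest.
\end{theorem}

\begin{cor}\label{cor:patterns}
\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item No nonempty connected sum of knots $(K_i)_{p_i,1}$, with every $p_i$ even and every $\Arf(K_i)=1$, is slice.
\item If $\Arf(K)=1$, $p$ is even, and $P$ is any pattern with nonzero winding number, then $P(K_{p,1})\#-P(O)$ has infinite order in the concordance group.
\end{enumerate}
\end{cor}

If $K$ is fibered and negative amphichiral with irreducible Alexander polynomial, then $K_{2n,1}$ is algebraically slice but not ribbon \cite{Miy94,KW18}. These knots are long-standing candidates for counterexamples to the slice--ribbon conjecture. Theorem~\ref{thm:main} eliminates all of those with $\Arf(K)=1$.

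The $\bZ/2$-homology ball in Theorem~\ref{thm:sum} cannot be replaced by a rational one, as the figure-eight knot shows. Miyazaki's question for companions with Arf invariant zero is not settled here. For $p$ odd the non-sliceness of $K_{p,1}$ is classical, and this paper does not determine its order.

\subsection{Relations with earlier work}
Dai, Kang, Mallick, Park and Stoffregen proved that the $(2,1)$-cable of the figure-eight knot is not slice, and extended this to Floer-thin companions with Arf invariant one \cite{DKMPS24}. A second proof for the figure-eight knot was given in \cite{ACMPS23}, using a sequence of twists that makes the companion slice. Kang, Park and Taniguchi combined those twists with real Seiberg--Witten theory to treat all even cables of the figure-eight knot and of knots with a similar sequence of twists \cite{KPT26,KPT25}; see also \cite{Hak26}. Odd cables are studied in \cite{HKPS22,KP22}. Miyazawa, Park and Taniguchi \cite{MPT25} proved Corollary~\ref{cor:patterns}(ii) for the $(2,1)$-cable of the figure-eight knot and patterns of odd winding number.

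Several ingredients below are borrowed. The use of the involution inside a cyclic cover of $2$-power degree comes from \cite{KPT25}. Real invariants of two interchanged pieces are related to ordinary invariants of one piece in \cite{Kuh26,LO26}. Lemma~\ref{lem:omega} adapts the gluing construction of \cite{CFHH13}, and the decompositions in Section~\ref{sec:handle} are of the kind used by Gordon \cite{Gor83}. Proposition~\ref{prop:model} is related to Stoffregen's comparison of $\mathrm{Pin}(2)$- and $\bZ/4$-equivariant correction terms \cite{Sto17}.

\subsection{Outline and organization}
The exterior of a slice disc for $K_{p,1}$ has a cyclic cover of $2$-power degree that is trivial over the exterior of $K$. After handles are attached, the real equations on this cover give a map from a sphere to a smash power of the \emph{ordinary} Floer space of $S^3_{1/r}(K)$, with $r$ odd. The Rokhlin invariant of this homology sphere is $\Arf(K)$.

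Two things prevent one from reading off this invariant directly. The first is that only the symmetry $\bZ/4\subset\mathrm{Pin}(2)$ survives, and the real Dirac operator loses the parity that detects the Rokhlin invariant. (Compare the loss of mod two gradings in \cite{Li26}.) The second is that the number of smash factors is usually even. Both difficulties are overcome by a cohomology class that is invariant under conjugation, and whose invariance comes from reflections in $(-2)$-spheres.

Section~\ref{sec:model} contains the equivariant topology. Section~\ref{sec:floer} constructs the real maps and the invariant class. Section~\ref{sec:four} constructs the cover, and Section~\ref{sec:proofs} proves the theorems.

\section{The finite-dimensional model}\label{sec:model}

Let $\bF$ be the field with two elements. In this section all cohomology has coefficients in $\bF$. Let $G=\mathrm{Pin}(2)=S^1\cup jS^1$, with subgroups $C_4=\langle j\rangle$ and $C_2=\{\pm1\}$. Let $\tilde\bR$ be the sign representation of $G/S^1$. Set $B_1=EG/S^1$ and $B_2=EG/C_2$. Then
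\[
H^*(BG)=\bF[Q,v]/(Q^3),\qquad H^*(B_1)=\bF[U],\qquad H^*(B_2)=\bF[\upsilon],
\]
where $Q,v,U,\upsilon$ have degrees $1,4,2,1$. Under pullback, $v\mapsto U^2$ and $U\mapsto\upsilon^2$.

\begin{defn}
A \emph{Floer space} is a triple $\sX=(X,s,\nu)$, where $s,\nu\ge0$ are integers and $X$ is a finite pointed $G$-complex such that $X^{S^1}$ is $G$-homotopy equivalent to $(\tilde\bR^s)^+$ and $G$ acts freely on $X\setminus X^{S^1}$. Smash products are formed by smashing the spaces and adding the integers. Write $\sS=(S^0,0,0)$.
\end{defn}

Given a space $B$ with a map to $BG$, let $X_B$ be the associated bundle over $B$ with fibre $X$, with the section of basepoints collapsed. Define
\[
h^d_B(\sX)=\tilde H^{d+s+2\nu}(X_B),\qquad \rho\colon h^d_B(\sX)\to H^{d+2\nu}(B),
\]
where $\rho$ is restriction to $X^{S^1}$ followed by the Thom isomorphism. There are products $h^d_B(\sX)\otimes h^e_B(\sX')\to h^{d+e}_B(\sX\wedge\sX')$, and $\rho$ is multiplicative. By the localization theorem, the following define integers $\delta(\sX)$ and $\beta(\sX)$:
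\begin{align*}
2\delta(\sX)&=\min\{d:\rho(x)\ne0\text{ for some }x\in h^d_{B_1}(\sX)\},\\
2\beta(\sX)+1&=\min\{d:\rho(y)=Qv^a\text{ for some }y\in h^d_{BG}(\sX)\text{ and }a\ge0\}.
\end{align*}

\begin{defn}
A \emph{unit} of $\sX$ is a class $x\in h^0_{B_1}(\sX)$ with $\rho(x)\neq0$. It is \emph{invariant} if it is fixed by the action of $j\in G/S^1$.
\end{defn}

Thus $\sX$ has a unit if and only if $\delta(\sX)\le0$.

\begin{defn}
A \emph{local map} $\sS\to\sX$ is a pointed $C_4$-map
\[
f\colon(\cU_0\oplus\cW_0)^+\to(\cU_1\oplus\cW_1)^+\wedge X
\]
that is a homotopy equivalence on $C_2$-fixed sets. Here $\cU_i$ and $\cW_i$ are real representations of $C_4$ on which $j^2$ acts by $+1$ and $-1$ respectively, and
\[
\dim\cU_0=\dim\cU_1+s,\qquad\dim\cW_0=\dim\cW_1+2\nu.
\]
\end{defn}

\begin{prop}\label{prop:model}
Suppose there is a local map $\sS\to\sX_0\wedge\sX_1\wedge\dots\wedge\sX_l$.
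\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The sum $\delta(\sX_0)+\dots+\delta(\sX_l)$ is nonnegative.
\item If each of $\sX_1,\dots,\sX_l$ has an invariant unit, then $\beta(\sX_0)\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sX$ be the smash product and $f$ the local map. Let $B$ be a space over $BC_4=EG/C_4$, and let $x\in h^d_B(\sX)$ with $d<0$. Multiply $x$ by the Thom class of $\cU_1\oplus\cW_1$ and pull back by $f$. By the Thom isomorphism the result lies in $H^d(B)=0$. Now restrict to the $C_2$-fixed sets, where $f$ is a homotopy equivalence on each fibre. Since $X^{C_2}=X^{S^1}$, this gives
\begin{equation}\label{eq:vanish}
\mathbf{e}(\cW_1)\,\rho(x)=0\quad\text{in }H^*(B).
\end{equation}
Here $\mathbf{e}$ is the mod two Euler class, and $\mathbf{e}(\cW_1)$ pulls back to $\upsilon^{\dim\cW_1}$ on $B_2$.

For (i), take $B=B_2$ and let $x$ be the product of classes realizing the $\delta(\sX_a)$. Then $\rho(x)$ is a power of $\upsilon$, so \eqref{eq:vanish} shows that $x$ cannot have negative degree.

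For (ii), let $T_1$ and $T_2$ be the mapping tori of the involutions $j$ on $B_1$ and $B_2$. There are maps $T_2\to T_1\to BG$, and the composite factors through $BC_4$. The class $Q$ pulls back to the generator of the first cohomology of the base circle. So for $z\in H^*(T_2)$, the product $Qz$ is the image of $z|_{B_2}$ under the connecting map of the Wang sequence. That map is injective, because $j$ acts trivially on $\bF[\upsilon]$. Hence
\begin{equation}\label{eq:wang}
Qz\neq0\quad\text{whenever}\quad z|_{B_2}\neq0.
\end{equation}
The Wang sequence over $T_1$ shows that an invariant unit of $\sX_a$ lifts to a class $x_a\in h^0_{T_1}(\sX_a)$. The restriction of $\rho(x_a)$ to $B_2$ is a power of $\upsilon$.

Suppose $\beta(\sX_0)\le-1$. Choose $y\in h^d_{BG}(\sX_0)$ with $d\le-1$ and $\rho(y)=Qv^b$. Pull back all the classes to $T_2$, and let $x=y\,x_1\cdots x_l\in h^d_{T_2}(\sX)$. Then
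\[
\mathbf{e}(\cW_1)\rho(x)=Qz,\qquad z=\mathbf{e}(\cW_1)\,v^b\rho(x_1)\cdots\rho(x_l),
\]
and $z|_{B_2}$ is a power of $\upsilon$. So \eqref{eq:vanish} contradicts \eqref{eq:wang}.
\end{proof}

\begin{exmp}
Let $X$ be the unreduced suspension of $G$, and $\sX=(X,0,1)$. This is the Floer space of $+1$-surgery on the figure-eight knot \cite{Man16}. The image of $\rho$ is the ideal $(U)$ over $B_1$ and the ideal $(Q,v)$ over $BG$, so $\delta(\sX)=0$ and $\beta(\sX)=-1$. The group $h^0_{B_1}(\sX)$ has rank one, so the unit is invariant. By Proposition~\ref{prop:model}(ii), no positive smash power of $\sX$ receives a local map from $\sS$.
\end{exmp}

\section{Floer spaces of three-manifolds}\label{sec:floer}

\subsection{The ordinary theory}
Let $(Y,\fs)$ be a \spinc{} rational homology sphere with a metric $g$. Manolescu's finite-dimensional approximation \cite{Man03} produces a Conley index $\cI(Y)$ and a rational number $n(Y,\fs,g)$. The latter is characterized by the formula
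\begin{equation}\label{eq:index}
\ind_{\bC}D^+_{Z,\ft}=\frac{c_1(\ft)^2-\sigma(Z)}{8}+\sum_a n(Y_a,\ft|_{Y_a},g_a)
\end{equation}
for the Atiyah--Patodi--Singer index on a \spinc{} $4$-manifold $(Z,\ft)$ bounded by rational homology spheres $Y_a$. Let $\cU(Y)$ and $\cW(Y)$ be the spans of the coclosed forms and of the spinors with nonpositive eigenvalue in the approximation.

If $Y$ is an integral homology sphere and the approximation is large, then
\[
\sX(Y)=\big(\cI(Y),\ \dim_{\bR}\cU(Y),\ \dim_{\bC}\cW(Y)+n(Y,g)\big)
\]
is a Floer space. Its invariants are the correction terms $\delta(Y)$ and $\beta(Y)$ of \cite{Man16}. The following facts will be used.

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F:beta} $\beta(-Y)=-\beta(Y)$, and $\beta(Y)$ reduces modulo two to the Rokhlin invariant $\mu(Y)$ \cite{Man16}.

\item\label{F:delta} For every \spinc{} rational homology sphere, $\delta$ is half the Heegaard Floer correction term over $\bF$ \cite{LM18,KLT20,CG13,Ram18}. In particular it is additive under connected sum, and it vanishes on the boundary of a \spinc{} rational homology ball.

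\item\label{F:psc} If $g$ has positive scalar curvature, then the invariant set of the approximate flow is the nondegenerate reducible point. Hence $\cI(Y)\simeq(\cU(Y)\oplus\cW(Y))^+$ and $\delta(Y,\fs)=-n(Y,\fs,g)$ \cite{Man03}.

\item\label{F:BF} Let $Z$ be a compact connected spin $4$-manifold with $b_1(Z)=0$, bounded by rational homology spheres $Y_a$. The relative Bauer--Furuta invariant \cite{Man03,Kha15,Man16} is represented by a $G$-map
\[
\Psi\colon(\cU_0\oplus\cW_0)^+\to(\cU_1\oplus\cW_1)^+\wedge\bigwedge_a\cI(Y_a),
\]
where the $\cU_i$ are spaces of forms, the $\cW_i$ are spaces of spinors, and
\[
\dim_\bC\cW_0-\dim_\bC\cW_1=\ind_\bC D^+_Z+\sum_a\dim_\bC\cW(Y_a).
\]
On $S^1$-fixed sets, $\Psi$ is induced by a linear injection $\cU_0\to\cU_1\oplus\bigoplus_a\cU(Y_a)$ with cokernel $H^+(Z;\bR)$.

\item\label{F:cob} Let $(W,\ft)$ be a negative definite \spinc{} cobordism from $Y_0$ to $Y_1$, both integral homology spheres, with $H_1(W;\bZ)=0$ and $c_1(\ft)^2+b_2(W)=0$. It induces a map
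\[
\Psi^*_{W,\ft}\colon h^0_{B_1}(\sX(Y_1))\to h^0_{B_1}(\sX(Y_0))
\]
that takes units to units. This map is unchanged by diffeomorphisms of $W$ supported in the interior, and it satisfies the composition law \cite{Man03,Man07,Kha15}. Charge conjugation gives $j\Psi^*_{W,\ft}=\Psi^*_{W,\bar\ft}\,j$.
\end{enumerate}

\begin{lem}\label{lem:upper}
If $\sX(Y)$ has an invariant unit, then $\beta(Y)\le0$.
\end{lem}

\begin{proof}
By \eqref{eq:index}, the map \ref{F:BF} for $Z=[0,1]\times Y$ is a local map $\sS\to\sX(-Y)\wedge\sX(Y)$. Proposition~\ref{prop:model}(ii) gives $\beta(-Y)\ge0$. Now use \ref{F:beta}.
\end{proof}

\subsection{Real maps}
The next proposition takes the fixed-point part of \ref{F:BF}, as in \cite{KMT24,KMT25}. For real structures over free involutions, see \cite{Nak13,MPT25}.

\begin{prop}\label{prop:real}
Let $\tilde Z$ be a compact connected spin $4$-manifold with $b_1(\tilde Z)=0$. Let $\tau$ be a free orientation-preserving isometric involution, with a lift $\tilde\tau$ to the spin structure satisfying $\tilde\tau^2=-1$. Assume that
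\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\partial\tilde Z=\tilde L\sqcup\bigsqcup_a(Y_a\sqcup\tau Y_a)$, where the $Y_a$ are integral homology spheres and $\tilde L$ is a union of round spherical space forms;
\item the intersection form is negative semidefinite on the $(-1)$-eigenspace of $\tau$;
\item $\ind_\bC D^+_{\tilde Z}=2\sum_an(Y_a,g_a)$.
\end{enumerate}
Then there is a local map $\sS\to\bigwedge_a\sX(Y_a)$.
\end{prop}

\begin{proof}
The lift $\tilde\tau$ commutes with $G$. So $I=j\tilde\tau$ is an involution that commutes with $j$. It acts antilinearly on spinors and by $-\tau^*$ on forms.

The Seiberg--Witten map, the gauge conditions and the spectral projections in \ref{F:BF} are invariant under the compact group generated by $G$ and $\tilde\tau$. Choose the finite-dimensional subspaces and the index pairs invariant under this group. Then $\Psi$ is equivariant, and it restricts to a $C_4$-map $\Psi^I$ between $I$-fixed sets.

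The involution $I$ interchanges the factors of $\cI(Y_a)\wedge\cI(\tau Y_a)$. Projection to the first factor identifies its fixed set with $\cI(Y_a)$, and $j$ acts there in the usual way. By \ref{F:psc}, the Conley index of $\tilde L$ is equivariantly the sphere $(\cU(\tilde L)\oplus\cW(\tilde L))^+$. Absorb this sphere into $(\cU_1\oplus\cW_1)^+$. Then
\[
\Psi^I\colon(\cU_0^I\oplus\cW_0^I)^+\to(\cU_1^I\oplus\cW_1^I)^+\wedge\bigwedge_a\cI(Y_a).
\]
On $C_2$-fixed sets, $\Psi^I$ is induced by a linear injection with cokernel $H^+(\tilde Z;\bR)^{-\tau^*}$. This cokernel is zero by (ii). Finally, the fixed space of an antilinear involution has real dimension equal to the complex dimension of the whole space. By (iii),
\[
\dim_\bR\cW_0^I-\dim_\bR\cW_1^I=2\sum_a\big(n(Y_a,g_a)+\dim_\bC\cW(Y_a)\big).
\]
Thus $\Psi^I$ is a local map.
\end{proof}

\subsection{Invariant units}

\begin{prop}\label{prop:unit}
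Let $K$ be a knot and $r\ge1$. If $\delta(S^3_{-1/r}(K))=0$, then $\sX(S^3_{1/r}(K))$ has an invariant unit.
\end{prop}

\begin{proof}
Write $Y_\pm=S^3_{\pm1/r}(K)$. It is obtained by $\pm1$-surgery on each of $r$ parallel copies of $K$, pushed off with the zero framing. Let $W_-$ be the trace of the $(-1)$-surgeries, a cobordism from $S^3$ to $Y_-$. Let $W_+$ be the trace of the $(+1)$-surgeries with its orientation reversed, a cobordism from $Y_+$ to $S^3$. Both have $H_1=0$ and intersection form $\langle-1\rangle^r$.

In $W=W_+\cup_{S^3}W_-$, the two handles attached along the $a$-th copy of $K$ have cores that form a sphere $S_a$. These $r$ spheres are disjoint and have self-intersection $-2$. Orient the bases $\{e_a^\pm\}$ of $H_2(W_\pm)$ given by the handles so that $[S_a]=e_a^++e_a^-$. Let $\ft$ be the \spinc{} structure on $W$ with $\langle c_1(\ft),e_a^\pm\rangle=1$ for all $a$, and let $\ft_\pm$ be its restriction to $W_\pm$.

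The reflection in $S_a$ is a diffeomorphism supported near $S_a$. It acts on homology by $x\mapsto x+(x\cdot S_a)S_a$, so it sends $e_a^\pm$ to $-e_a^\mp$ and fixes the other basis elements. The product of the $r$ reflections therefore carries $\ft$ to $\bar\ft$. Hence
\begin{equation}\label{eq:reflect}
\Psi^*_{W,\ft}=\Psi^*_{W,\bar\ft}.
\end{equation}

By hypothesis $\sX(Y_-)$ has a unit $\xi$. The group $h^0_{B_1}(\sX(S^3))$ has a single nonzero element $1$, so
\[
\Psi^*_{W_-,\ft_-}(\xi)=1=\Psi^*_{W_-,\bar\ft_-}(\xi).
\]
Let $x=\Psi^*_{W_+,\ft_+}(1)$, which is a unit of $\sX(Y_+)$. By \ref{F:cob} and \eqref{eq:reflect},
\[
jx=\Psi^*_{W_+,\bar\ft_+}(1)=\Psi^*_{W,\bar\ft}(\xi)=\Psi^*_{W,\ft}(\xi)=x.\qedhere
\]
\end{proof}

\section{Four-manifolds from cables}\label{sec:four}

Given an integer-valued homomorphism $\phi$ on first homology and a root of unity $\zeta$, let $\bC_\zeta$ be the local system with holonomy $\zeta^\phi$. A space is \emph{$\zeta$-acyclic} if all of its homology with these coefficients vanishes.

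\subsection{A handle on the companion torus}\label{sec:handle}
Let $K$ be a knot with exterior $E$, meridian $m$ and longitude $\ell$. Let $p\geq2$, and write
\[
M=S^3_0(K_{p,1})=E\cup_{\partial E}\cN.
\]
Let $\psi\colon H_1(M)\to\bZ$ send the meridian of the cable to $1$. Then $\psi(m)=p$ and $\psi(\ell)=0$.

The piece $\cN$ does not depend on $K$. It is obtained from a cable space by filling along a slope that meets the regular fibre $p$ times. So $\cN$ is Seifert fibered over the disc with two exceptional fibres of order $p$. Its regular fibre on $\partial E$ is $h=m+p\ell$.

For $r\in\{p-1,p,p+1\}$, let
\[
\gamma_r=m+r\ell=h+(r-p)\ell\subset\partial E.
\]
Attach a $2$-handle to $[0,1]\times M$ along $\gamma_r$, with the framing given by $\partial E$. Call the result $W_r'$. Its outgoing boundary is the connected sum of the Dehn fillings $E(\gamma_r)=S^3_{1/r}(K)$ and $\cN(\gamma_r)$. This is a rational homology sphere, since $\psi(\gamma_r)\ne0$.

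If $r=p\pm1$, then $\gamma_r$ meets $h$ once and $\cN(\gamma_r)$ is a lens space. If $r=p$, then $\cN(\gamma_r)$ is a connected sum of two lens spaces. Attach $3$-handles along the connected sum spheres. This gives a cobordism
\[
W_r\colon M\longrightarrow S^3_{1/r}(K)\sqcup L,
\]
where $L$ consists of one or two lens spaces. The map $H_2(M;\bQ)\to H_2(W_r;\bQ)$ is onto, so $\sigma(W_r)=0$. If $\zeta^p=1$, then the local system $\bC_\zeta$ defined by $\psi$ extends over $W_r$.

\begin{lem}\label{lem:sign}
There is a choice $r^*\in\{p-1,p+1\}$ with the following property. If $\zeta\ne1$, $\zeta^p=1$ and $M$ is $\zeta$-acyclic, then the Hermitian intersection form on $H_2(W_r;\bC_\zeta)$ is negative semidefinite for $r=r^*$ and for $r=p$.
\end{lem}

\begin{proof}
The map $H_2(W_r';\bC_\zeta)\to H_2(W_r;\bC_\zeta)$ is onto and preserves the forms, so it suffices to consider $W_r'$. Since $M$ is $\zeta$-acyclic, $H_2(W_r';\bC_\zeta)$ has rank one. It is generated by the core of the handle together with any twisted $2$-chain $\Sigma$ in $M$ bounded by $\gamma_r$.

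The local system is trivial on $E$, and $\ell$ bounds a Seifert surface $\Sigma_E\subset E$. The fibre $h$ is central in $\pi_1(\cN)$, so it commutes with the meridian of the cable, which has holonomy $\zeta$. The resulting singular torus shows that $(1-\zeta)h$ is a twisted boundary in $\cN$. Hence $h$ bounds a twisted chain $\Sigma_\cN$ in $\cN$. Take $\Sigma$ to be the sum of $\Sigma_\cN$, $(r-p)\Sigma_E$, and a chain in $\partial E$.

Up to a fixed sign, the self-intersection of the generator is the intersection number of $\Sigma$ with the framing push-off of $\gamma_r$. This push-off may be taken in the normal direction to $\partial E$, into $E$. It then meets only $\Sigma_E$, with intersection number $\ell\cdot\gamma_r=\ell\cdot m$. So the self-intersection is $\epsilon(r-p)$, for a sign $\epsilon$ that is independent of $r$ and $\zeta$. Take $r^*=p-\epsilon$.
\end{proof}

\subsection{Gluing two disc exteriors}
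For the rest of this section, assume the hypotheses of Theorem~\ref{thm:sum}. Write $J_i=(K_i)_{p_i,1}$. The objects of Section~\ref{sec:handle} for the pair $(K_i,p_i)$ will carry a subscript $i$.

\begin{lem}\label{lem:omega}
There are a compact connected spin $4$-manifold $\Omega$ with $\partial\Omega=M_1\sqcup\dots\sqcup M_k$, a surjection $\phi\colon H_1(\Omega)\to\bZ$ and an integer $u\neq0$ such that:
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\phi$ restricts to $u\psi_i$ on $M_i$;
\item $b_1(\Omega)=1$ and $\sigma(\Omega)=0$;
\item if $\zeta\ne1$ has $2$-power order, then $H_1(\Omega;\bC_\zeta)=0$;
\item if in addition $\zeta^u\ne1$, then $\Omega$ and all the $M_i$ are $\zeta$-acyclic.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w$ be the winding number of $P$, and let $J^0$ be the connected sum of $k$ copies of $P(O)$. Let $\eta_1,\dots,\eta_k$ be the axes of the $k$ patterns. Thus $J$ is obtained from $J^0$ by replacing a tubular neighbourhood of each $\eta_i$ by the exterior of $J_i$. Under this replacement, the meridian $m_{\eta_i}$ is the longitude of $J_i$, and the longitude of $\eta_i$ is the meridian of $J_i$. The complement $M^\circ$ of these neighbourhoods in $S^3_0(J^0)$ is also a submanifold of $S^3_0(J)$. Its first homology is generated by the $m_{\eta_i}$ and the meridian $m_J$ of the knot.

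Let $A$ be the exterior of the given disc for $J$, and let $A^0$ be the exterior of a slice disc for $J^0$ in $B^4$. Their boundaries are $S^3_0(J)$ and $S^3_0(J^0)$. Define
\[
\Omega=A\cup_{M^\circ}(-A^0).
\]
Its $i$-th boundary component is the exterior of $J_i$ filled along the longitude, which is $M_i$.

The inclusion of $m_J$ into either exterior is an isomorphism on $\bF$-homology. So each spin structure on the boundary extends over the exterior. Choose the ones that agree with the spin structure of $S^3$ on the knot exteriors. For both of them, $m_J$ and the $m_{\eta_i}$ inherit the bounding spin structure. So they agree on $M^\circ$, and $\Omega$ is spin.

Let $\phi$ be a surjection $H_1(A)\to\bZ$. Then $\phi(m_J)$ is odd. Define $\phi$ on $A^0$ to take the same value on $m_J$. The two definitions agree on $M^\circ$, since both vanish on the $m_{\eta_i}$. This proves (i), with $u=w\phi(m_J)$.

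The rational Mayer--Vietoris sequence gives $b_1(\Omega)=1$. It also identifies $H_2(\Omega;\bQ)$ with the span of the $m_{\eta_i}$ in $H_1(M^\circ;\bQ)$. These classes are the images of the capped Seifert surfaces in the $M_i$. So $H_2(\Omega;\bQ)$ is carried by the boundary, which proves (ii).

Now let $\zeta\ne1$ have order $2^a$. The module $\bF[\bZ/2^a]$ has a filtration with trivial quotients. So the $2^a$-fold cyclic cover of the pair $(A,m_J)$ has vanishing homology over $\bF$, and hence over $\bC$. The circle $m_J$ has nontrivial holonomy, so it is $\zeta$-acyclic. Therefore $A$ is $\zeta$-acyclic, and likewise $A^0$. Since $H_0(M^\circ;\bC_\zeta)=0$, the Mayer--Vietoris sequence gives (iii).

By duality, $\partial A^0$ is $\zeta$-acyclic. If $\zeta^u\ne1$, then so are the neighbourhoods of the $\eta_i$ and their boundary tori. Hence $M^\circ$ is $\zeta$-acyclic, then $\Omega$ is, and by duality so is $\partial\Omega$.
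\end{proof}

\subsection{The cyclic cover}
Let $N$ be the largest power of two that divides all the integers $up_i$. Call an index $i$ \emph{minimal} if $up_i/N$ is odd. These are the indices named in Theorem~\ref{thm:sum}. Since all the $p_i$ are even, $N$ does not divide $u$; in particular $N\ge2$. Set
\[
r_i=\begin{cases}r_i^*&\text{if $i$ is minimal},\\ p_i&\text{otherwise},\end{cases}
\qquad Y_i=S^3_{1/r_i}(K_i).
\]
Thus $r_i$ is odd if and only if $i$ is minimal.

\begin{prop}\label{prop:cover}
There is a local map $\sS\to\bigwedge_{i=1}^k\sX(Y_i)^{\wedge N/2}$.
\end{prop}

\begin{proof}
Let $Z$ be obtained from $\Omega$ by attaching $W_{r_i}$ to each $M_i$. Then $\partial Z=\bigsqcup_i(Y_i\sqcup L_i)$, and $\sigma(Z)=0$ by Novikov additivity. Give $Z$ a metric that is a product near the boundary and round on the $L_i$.

The attaching circles $\gamma_{r_i}$ satisfy $\phi(\gamma_{r_i})=up_i$. So $\phi$ modulo $N$ extends over $Z$, and it defines a connected cyclic cover $\tilde Z\to Z$ of degree $N$. Let $\tau$ be the deck transformation of order two. The boundary of $\tilde Z$ consists of round spherical space forms and $N$ copies of each $Y_i$, which $\tau$ interchanges in pairs. It remains to verify the other hypotheses of Proposition~\ref{prop:real}.

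\medskip\noindent\emph{Homology.}
There is a decomposition
\[
H_*(\tilde Z;\bC)=\bigoplus_{\zeta^N=1}H_*(Z;\bC_\zeta),
\]
which is orthogonal for the intersection form. As $Z$ is built from $\Omega$ with $2$- and $3$-handles, $H_1(Z;\bC_\zeta)$ is a quotient of $H_1(\Omega;\bC_\zeta)$. The latter vanishes for $\zeta\ne1$. For $\zeta=1$ it has rank one and is killed by any of the $2$-handles. Hence $b_1(\tilde Z)=0$.

The $(-1)$-eigenspace of $\tau$ is the sum over the primitive $N$-th roots $\zeta$. For such a root, $\zeta^u\ne1$ and $(\zeta^u)^{p_i}=1$. By Lemma~\ref{lem:omega}(iv), the form on $H_2(Z;\bC_\zeta)$ is the orthogonal sum of the forms of the $W_{r_i}$. These are negative semidefinite by Lemma~\ref{lem:sign}, applied to $\zeta^u$.

\medskip\noindent\emph{The spin structure.}
Let $\fs$ be a spin structure on $\Omega$. One of the two spin structures on $M_i$ agrees with that of $S^3$ on the exterior of $J_i$. The other differs from it by $\psi_i$ modulo two, which vanishes on $E_i$ because $p_i$ is even. So $\fs$ agrees on $E_i$ with the spin structure of $S^3$.

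Consequently $m$ and $\ell$ are both bounding on $\partial E_i$, and $m+r\ell$ is bounding if and only if $r$ is even. That is, $\fs$ extends over the $i$-th $2$-handle if and only if $i$ is not minimal.

Let $\hat\Omega\to\tilde\Omega\to\Omega$ be the cyclic covers of degrees $2N$ and $N$ defined by $\phi$. Let $\tilde\fs$ be the pullback of $\fs$ to $\tilde\Omega$, twisted by the real line bundle associated with the double cover $\hat\Omega\to\tilde\Omega$. A generator of the deck group of $\hat\Omega$ induces an automorphism $\theta$ of $\tilde\fs$. It covers a generator of the deck group of $\tilde\Omega$ and satisfies $\theta^N=-1$.

The real line bundle has holonomy $(-1)^{up_i/N}$ along each lift of $\gamma_{r_i}$. This is nontrivial exactly when $i$ is minimal. Hence $\tilde\fs$ extends over all the $2$-handles of $\tilde Z$, and then over the $3$-handles. The extension is unique, so $\theta$ extends too. The map $\tilde\tau=\theta^{N/2}$ is a lift of $\tau$ with $\tilde\tau^2=-1$.

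\medskip\noindent\emph{The index.}
For each $\omega\in\bC$ with $\omega^N=-1$, the map $\omega^{-1}\theta$ generates an action of $\bZ/N$ on the spinor bundle of $\tilde Z$. The quotient is a \spinc{} structure $\ft_\omega$ on $Z$, with a connection that is flat on the determinant line. Its spinors form the $\omega$-eigenspace of $\theta$. Since $c_1(\ft_\omega)^2=\sigma(Z)=0$, formula \eqref{eq:index} gives
\begin{equation}\label{eq:sumindex}
\ind_\bC D^+_{\tilde Z}=\sum_\omega\ind_\bC D^+_{Z,\ft_\omega}
=N\sum_in(Y_i,g_i)+\sum_{i,\omega}n(L_i,\ft_\omega),
\end{equation}
where $n(L_i,\ft_\omega)$ is summed over the components of $L_i$.

Each term of the last sum vanishes. To see this, note that over $\Omega$ the structure $\ft_\omega$ is $\fs$ twisted by a flat line bundle whose holonomy factors through $\phi$. Its restriction to $\cN_i(\gamma_{r_i})$ is determined by its restriction to $\cN_i$ and the $2$-handle. Replace $E_i$ by the exterior of the unknot, so that $M_i$ becomes $S^1\times S^2$. Since $\ell$ is bounding and $\phi(\ell)=0$, both $\fs|_{\cN_i}$ and $\phi|_{\cN_i}$ extend over $S^1\times S^2$, and then over $S^1\times B^3$.

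It follows that $\ft_\omega$ extends from $\cN_i(\gamma_{r_i})$ over the union of $S^1\times B^3$ and the $2$-handle. This union is a rational homology ball, because $\gamma_{r_i}$ winds $p_i$ times around $S^1$. Its boundary is $\cN_i(\gamma_{r_i})$. By \ref{F:delta}, the $\delta$-invariants of the components of $(L_i,\ft_\omega)$ sum to zero. By \ref{F:psc}, $n(L_i,\ft_\omega)=0$.

So \eqref{eq:sumindex} is hypothesis (iii) of Proposition~\ref{prop:real}, with each $Y_i$ listed $N/2$ times.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

The hypothesis of Proposition~\ref{prop:unit} will be checked using the Heegaard Floer concordance invariant $V_0(K)\ge0$. It has the following properties.

\begin{enumerate}[label=(V\arabic*),leftmargin=*]
\item\label{V:surg} For $r\ge1$, one has $\delta(S^3_{1/r}(K))=-V_0(K)$ and $\delta(S^3_{-1/r}(K))=V_0(-K)$. This is \cite[Proposition~1.6]{NW15} combined with \ref{F:delta}.

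\item\label{V:sub} $V_0(K\#K')\le V_0(K)+V_0(K')$ \cite[Proposition~6.1]{BCG17}.

\item\label{V:cob} If $S^3_0(K)$ and $S^3_0(K')$ are rationally homology cobordant, then $V_0(K)=V_0(K')$ and $V_0(-K)=V_0(-K')$. Indeed, $d_{1/2}(S^3_0(K))=\frac12-2V_0(K)$ by \cite[Proposition~4.12]{OS03}, and $d_{1/2}$ is invariant under rational homology cobordisms with a torsion \spinc{} structure \cite[Proposition~4.5]{LR14}. Such a structure exists because the intersection form of the cobordism is zero.

\item\label{V:sat} If $P'$ is a pattern with nonzero winding number and $P'(O)$ is slice, then $S^3_0(P'(K))$ and $S^3_0(K)$ are rationally homology cobordant \cite[Theorem~2.1]{CFHH13}. So \ref{V:cob} applies to $P'(K)$ and $K$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Keep the notation of Section~\ref{sec:four}. Propositions~\ref{prop:cover} and~\ref{prop:model}(i) give $\sum_i\delta(Y_i)\ge0$. By \ref{V:surg}, this forces $V_0(K_i)=0$ for every $i$. Apply \ref{V:sat} to the composite of $P$ with the $(p_i,1)$-cable pattern. It gives
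\[
V_0(P(J_i))=0,\qquad V_0(-P(J_i))=V_0(-K_i).
\]

Removing a neighbourhood of a meridian from the interior of $A$ gives a rational homology cobordism between $S^3_0(J)$ and $S^3_0(O)$. Hence $V_0(-J)=0$ by \ref{V:cob}. The knot $-P(J_i)$ is concordant to the connected sum of $-J$ and the $P(J_a)$ with $a\ne i$. So \ref{V:sub} gives
\[
V_0(-K_i)=V_0(-P(J_i))\le V_0(-J)+\sum_{a\ne i}V_0(P(J_a))=0.
\]

Therefore $\delta(S^3_{-1/r_i}(K_i))=0$. By Proposition~\ref{prop:unit}, every $\sX(Y_i)$ has an invariant unit, and Lemma~\ref{lem:upper} gives $\beta(Y_i)\le0$. On the other hand, Proposition~\ref{prop:model}(ii) applies to the local map of Proposition~\ref{prop:cover}, with any one of the factors as $\sX_0$. It gives $\beta(Y_i)\ge0$. Hence $\beta(Y_i)=0$, and $\mu(Y_i)=0$ by \ref{F:beta}.

The surgery formula for the Rokhlin invariant reads $\mu(S^3_{1/r}(K))=r\Arf(K)$ modulo two \cite{Sav02}. For a minimal index $i$ the integer $r_i$ is odd, so $\Arf(K_i)=0$.
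\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:patterns}]
For (i), take $P$ to be the identity pattern. For (ii), let $P'$ be obtained by tying $-P(O)$ locally into $P$. Then $P'$ has the same winding number as $P$, the knot $P'(O)$ is slice, and $P'(K_{p,1})=P(K_{p,1})\#-P(O)$. Apply Theorem~\ref{thm:sum} to $P'$, with all $K_i=K$ and all $p_i=p$, for each $k\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K'$ be obtained from $K$ by successive cabling with parameters $(p_1,q_1),\dots,(p_l,q_l)$.

Hom's concordance invariant $\varepsilon$ satisfies $\varepsilon(K_{p,q})=\varepsilon(K)$ if $\varepsilon(K)\ne0$, and $\varepsilon(K_{p,q})=\varepsilon(T_{p,q})$ otherwise. It is nonzero on nontrivial torus knots, and a knot with $\varepsilon\ne0$ has infinite order \cite{Hom14}. So if some $|q_a|\geq2$, then $K'$ has infinite order. Assume from now on that every $q_a=\pm1$.

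A $(p,\pm1)$-cabling replaces $\Delta(t)$ by $\Delta(t^p)$. For $p$ odd it therefore preserves $\Delta(-1)$, and with it the Arf invariant. If all the $p_a$ are odd, then $\Arf(K')=1$ and $K'$ is not slice.

Otherwise, let $p_a$ be the first even parameter, and let $K''$ be the result of the first $a-1$ cablings. Then $\Arf(K'')=1$ and $K'=P(K''_{p_a,q_a})$, where $P$ is the composite of the remaining cable patterns. This pattern has nonzero winding number, and $P(O)=O$. After mirroring if necessary, $q_a=1$. By Corollary~\ref{cor:patterns}(ii), $K'$ has infinite order.
\end{proof}

\begin{thebibliography}{DKMPS24}

\bibitem[ACMPS23]{ACMPS23} P.~Aceto, N.~A. Castro, M.~Miller, J.~Park and A.~Stipsicz, \emph{Slice obstructions from genus bounds in definite 4-manifolds}, arXiv:2303.10587.

\bibitem[BCG17]{BCG17} J.~Bodn\'ar, D.~Celoria and M.~Golla, \emph{A note on cobordisms of algebraic knots}, Algebr. Geom. Topol. \textbf{17} (2017).

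\bibitem[CFHH13]{CFHH13} T.~Cochran, B.~Franklin, M.~Hedden and P.~Horn, \emph{Knot concordance and homology cobordism}, Proc. Amer. Math. Soc. \textbf{141} (2013).

\bibitem[CG13]{CG13} D.~Cristofaro-Gardiner, \emph{The absolute gradings on embedded contact homology and Seiberg--Witten Floer cohomology}, Algebr. Geom. Topol. \textbf{13} (2013).

\bibitem[DKMPS24]{DKMPS24} I.~Dai, S.~Kang, A.~Mallick, J.~Park and M.~Stoffregen, \emph{The $(2,1)$-cable of the figure-eight knot is not smoothly slice}, Invent. Math. \textbf{238} (2024).

\bibitem[Gor83]{Gor83} C.~McA. Gordon, \emph{Dehn surgery and satellite knots}, Trans. Amer. Math. Soc. \textbf{275} (1983).

\bibitem[Hak26]{Hak26} E.~Hakamada, \emph{On intersection forms of spin 4-manifolds with AR homology sphere boundary}, arXiv:2609.35931.

\bibitem[Hom14]{Hom14} J.~Hom, \emph{Bordered Heegaard Floer homology and the tau-invariant of cable knots}, J. Topol. \textbf{7} (2014).

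\bibitem[HKPS22]{HKPS22} J.~Hom, S.~Kang, J.~Park and M.~Stoffregen, \emph{Linear independence of rationally slice knots}, Geom. Topol. \textbf{26} (2022).

\bibitem[KP22]{KP22} S.~Kang and J.~Park, \emph{Torsion in the knot concordance group and cabling}, arXiv:2207.11870.

\bibitem[KPT25]{KPT25} S.~Kang, J.~Park and M.~Taniguchi, \emph{Smooth concordance of cables of the figure-eight knot}, arXiv:2505.03720.

\bibitem[KPT26]{KPT26} S.~Kang, J.~Park and M.~Taniguchi, \emph{Cables of the figure-eight knot via real Fr{\o}yshov invariants}, Geom. Topol. \textbf{30} (2026).

\bibitem[Kaw09]{Kaw09} A.~Kawauchi, \emph{Rational-slice knots via strongly negative-amphicheiral knots}, Commun. Math. Res. \textbf{25} (2009).

\bibitem[Kha15]{Kha15} T.~Khandhawit, \emph{A new gauge slice for the relative Bauer--Furuta invariants}, Geom. Topol. \textbf{19} (2015).

\bibitem[KW18]{KW18} M.~H. Kim and Z.~Wu, \emph{On rational sliceness of Miyazaki's fibered, $-$amphicheiral knots}, Bull. Lond. Math. Soc. \textbf{50} (2018).

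\bibitem[KMT24]{KMT24} H.~Konno, J.~Miyazawa and M.~Taniguchi, \emph{Involutions, links, and Floer cohomologies}, J. Topol. \textbf{17} (2024).

\bibitem[KMT25]{KMT25} H.~Konno, J.~Miyazawa and M.~Taniguchi, \emph{Involutions, knots, and Floer K-theory}, Compos. Math. \textbf{161} (2025).

\bibitem[Kuh26]{Kuh26} J.~Kuhrman, \emph{Miyazawa's invariant, Lefschetz numbers, and Seifert solids}, arXiv:2605.14996.

\bibitem[KLT20]{KLT20} \c{C}.~Kutluhan, Y.-J. Lee and C.~H. Taubes, \emph{HF $=$ HM, I--V}, Geom. Topol. \textbf{24} (2020).

\bibitem[LR14]{LR14} A.~S. Levine and D.~Ruberman, \emph{Generalized Heegaard Floer correction terms}, Proceedings of the G\"okova Geometry-Topology Conference 2013 (2014).

\bibitem[Li22]{Li22} J.~Li, \emph{Monopole Floer homology and real structures}, arXiv:2211.10768.

\bibitem[Li26]{Li26} J.~Li, \emph{Multi-framed real monopole Floer theory}, arXiv:2606.28596.

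\bibitem[LM18]{LM18} T.~Lidman and C.~Manolescu, \emph{The equivalence of two Seiberg--Witten Floer homologies}, Ast\'erisque \textbf{399} (2018).

\bibitem[LO26]{LO26} R.~Lipshitz and P.~Ozsv\'ath, \emph{Real bordered Floer homology}, arXiv:2604.20565.

\bibitem[Man03]{Man03} C.~Manolescu, \emph{Seiberg--Witten--Floer stable homotopy type of three-manifolds with $b_1=0$}, Geom. Topol. \textbf{7} (2003).

\bibitem[Man07]{Man07} C.~Manolescu, \emph{A gluing theorem for the relative Bauer--Furuta invariants}, J. Differential Geom. \textbf{76} (2007).

\bibitem[Man16]{Man16} C.~Manolescu, \emph{Pin(2)-equivariant Seiberg--Witten Floer homology and the triangulation conjecture}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[Miy94]{Miy94} K.~Miyazaki, \emph{Nonsimple, ribbon fibered knots}, Trans. Amer. Math. Soc. \textbf{341} (1994).

\bibitem[Miy23]{Miy23} J.~Miyazawa, \emph{A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots}, arXiv:2312.02041.

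\bibitem[MPT25]{MPT25} J.~Miyazawa, J.~Park and M.~Taniguchi, \emph{A satellite formula for real Seiberg--Witten Floer homotopy types}, arXiv:2504.03270.

\bibitem[Nak13]{Nak13} N.~Nakamura, \emph{$\mathrm{Pin}^-(2)$-monopole equations and intersection forms with local coefficients of four-manifolds}, Math. Ann. \textbf{357} (2013).

\bibitem[NW15]{NW15} Y.~Ni and Z.~Wu, \emph{Cosmetic surgeries on knots in $S^3$}, J. Reine Angew. Math. \textbf{706} (2015).

\bibitem[OS03]{OS03} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. \textbf{173} (2003).

\bibitem[Ram18]{Ram18} V.~G.~B. Ramos, \emph{Absolute gradings on ECH and Heegaard Floer homology}, Quantum Topol. \textbf{9} (2018).

\bibitem[Sav02]{Sav02} N.~Saveliev, \emph{Invariants for homology 3-spheres}, Encyclopaedia Math. Sci. \textbf{140}, Springer, 2002.

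\bibitem[Sto17]{Sto17} M.~Stoffregen, \emph{A remark on Pin(2)-equivariant Floer homology}, Michigan Math. J. \textbf{66} (2017).

\end{thebibliography}
\end{document}
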